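# Sharp partial regularity and generic regularity for minimizers of the unstable obstacle problem

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $n\ge3$. We study minimizers of $E(u)=\int\frac12|\nabla u|^2-u^+$. They are solutions of
$$-\Delta u=\chi_u,\qquad \chi_u:=1_{\{u>0\}}.$$
A *local minimizer* minimizes $E$, with its own boundary values, in a neighbourhood of each point. The singular set is $\Sigma=\{u=|\nabla u|=0\}$. Away from $\Sigma$, the free boundary is analytic and $u$ is analytic up to it from either side [MW].

**Known results.** Monneau and Weiss [MW] proved $\dim_H\Sigma\le n-2$, and their main theorem asserts that $\Sigma=\emptyset$. Chanillo, Kenig and To [CKT] found a gap in its proof for $n\geq3$. Andersson, Shahgholian and Weiss [ASW1] then constructed stable singularities in $\mathbb R^3$. They also showed that cross-shaped singularities of arbitrary solutions lie locally in $C^1$ manifolds of dimension $n-2$ [ASW2]. To my knowledge, $n-2$ is still the best bound for minimizers (see [FMP, §1.2]), and no generic regularity theorem is known.

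**Theorem A.** *Let $u$ be a local minimizer.*

1. *$\dim_H\Sigma\le n-3$, and $\Sigma$ is discrete if $n=3$. The bound is attained for every $n\ge3$.*
2. *There is a relatively closed set $\Sigma_*\subset\Sigma$, empty for $n\le5$ and of dimension at most $n-6$ otherwise, with the following property. At every $x\in\Sigma\setminus\Sigma_*$ one has $\sup_{B_r(x)}|u|\asymp r^2\log(1/r)$, and every normalized blow-up is a harmonic quadratic form of rank at least three.*

**Theorem B.** *Let $\Omega$ be a bounded smooth domain and $0\le k\le\infty$. For a residual set of data $g\in C^k(\partial\Omega)$, every minimizer satisfies $\Sigma=\Sigma_*$, and:*

1. *if $n\le8$, then $\Sigma=\emptyset$, so the whole free boundary is analytic;*
2. *if $n\ge9$, then $\dim_H\Sigma\le n-8-\varepsilon_n$ for some $\varepsilon_n>0$.*

Here a minimizer with datum $g$ is $\bar g+v$, where $\bar g$ is the harmonic extension and $v\in H^1_0$ minimizes $\int\frac12|\nabla v|^2-(\bar g+v)^+$. I do not claim that the numbers 6 and 8 are optimal.

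The bound $n-3$ does not follow from the planar result by dimension reduction, because the blow-up at a cross is a harmonic polynomial that retains no trace of minimality. The main new step is a second blow-up at cross points. It produces a stable solution of $\mathcal LA+A\log|A|=0$ in $\mathbb R^{n-2}$, where $\mathcal L$ is the logarithmic Laplacian up to an additive constant.

Section 2 follows the projection method of [ASW1, ASW2]. The use of ordered families and positive Jacobi fields follows ideas of [FRS, CMS, FY].

## 2. The first blow-up

### Minimality

For a solution $u$,
$$E(u+\zeta)-E(u)=\int\tfrac12|\nabla\zeta|^2-N,\qquad 0\le N:=(u+\zeta)^+-\chi_u\,(u+\zeta)\le|\zeta|1_{\{|u|\le|\zeta|\}}.\tag1$$
Call $\tau$ *$u$-admissible* if $0\le\chi_u+\tau\le1$. Then $u\tau\le0$ and $N\ge\tau(u+\zeta)$. If $u$ minimizes in a domain with Green operator $G$, the choice $\zeta=G\tau$ gives
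$$D_u(\tau):=\int|u\tau|-\tfrac12\int\tau\,G\tau\ge0.\tag2$$
Let $V=V_u$ be the measure $|\nabla u|^{-1}\mathcal H^{n-1}$ on $\{u=0\}\setminus\Sigma$. Using $t\zeta$ in (1) and letting $t\to0$ gives, for minimizers,
$$\int\zeta^2\,dV\le\int|\nabla\zeta|^2.\tag3$$

If on $B_{2r}$ either $|u|\ge Kr^2$, or $\partial_eu\ge Kr$ for a unit vector $e$, then
$$\int_{B_r}|\zeta|1_{\{|u|\le|\zeta|\}}\le\theta\int_{B_{2r}}\big(|\nabla\zeta|^2+r^{-2}\zeta^2\big)\qquad(\zeta\in H^1)\tag4$$
with $\theta=C/K$. The first case is immediate. In the second, the integral along each line parallel to $e$ is at most $2\sup\zeta^2/(Kr)$. We dualize (4) by applying the following inequality to $t\zeta$ and optimizing in $t$:
$$|\zeta\tau|\le|u\tau|+|\zeta|1_{\{|u|\le|\zeta|\}}\qquad(|\tau|\le1).\tag5$$

### The quadratic part

Write $v_s=e^{2s}v(e^{-s}\cdot)$ and $u_{x,s}=(u(x+\cdot))_s$. Let $\mathcal P$ be the space of harmonic quadratic forms. Polynomials carry the $L^2(\partial B_1)$ norm, and $\Pi v$ is the projection of $v|_{\partial B_1}$ onto $\mathcal P$. Green's identity gives
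$$\tfrac d{ds}\langle\Pi v_s,q\rangle=-\int_{B_1}q\,\Delta v_s\qquad(q\in\mathcal P).\tag6$$
Let $P_{x,s}=\Pi u_{x,s}$, and let $\ell_{x,s}$ be the affine Taylor polynomial of $u_{x,s}$ at $0$. The BMO estimate for $D^2u$ (cf. [ASW1, Prop. 3.7]) gives
$$\|u_{x,s}-\ell_{x,s}-P_{x,s}\|_{C^{1,1/2}(B_R)}\le C(n,R)\qquad(s\ge s_0).\tag7$$
The harmonic part of $u$ contributes only $O(e^{-s})$ here. Thus $s_0$ depends only on $R$, the distance to the boundary, and a bound for $u$ modulo $\mathcal P$. In particular $\sup_{B_r(x)}|u|\le Cr^2\log(1/r)$ for $x\in\Sigma$.

Write $x=(z,y)\in\mathbb R^2\times\mathbb R^m$ with $m=n-2$, and let $p=z_1z_2$. We call $\{z=0\}$ the *spine* and denote planar discs by $D_r$. Let $\mathcal C\subset\mathcal P$ be the manifold of forms of rank two, that is, of positive multiples of rotations of $p$. Put $\delta(P)=\operatorname{dist}(P,\mathcal C)/\|P\|$.

The tangent space $T_p\mathcal C$ consists of the elements of $\mathcal P$ that vanish on the spine. Hence, inside any fixed ball about $0$,
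$$q\perp T_p\mathcal C\ \Longrightarrow\ |q|\ge c\|q\|\text{ on some cylinder }D_c\times Q,\tag8$$
where $Q$ is a cube of side $c$.

**Lemma 1.** *Fix a small $\delta_0>0$, and then a small $\eta>0$. Suppose $s\ge s_0$ and*
$$1+\|\ell_{x,s}\|\le\eta\|P_{x,s}\|.\tag9$$

(a) *Then $\frac d{ds}\|P_{x,s}\|\ge c(n)$. If $\delta(P_{x,s})=\delta_0$, then also $\frac d{ds}\delta(P_{x,s})>0$.*

(b) *If $\delta(P_{x,s})\ge\delta_0$, all points of $B_{e^{-s}}(x)$ that satisfy (9) lie within $C(\delta_0)\eta e^{-s}$ of an $(n-3)$-plane through $x$.*

*Proof.* (a) By (6) and (7), as $\eta\to0$ the derivative $\dot P$ is uniformly close to the form $F(P)$ defined by $\langle F(P),q\rangle=\int_{B_1}q\chi_P$. Clearly $\langle F(P),P\rangle\ge c\|P\|$. If $P=Mp+q$ with $q\perp T_p\mathcal C$, then $\int_{B_1} q\chi_p=0$ by symmetry. By (8),
$$\langle F(P),q\rangle=\int_{B_1}|q|\,|\chi_P-\chi_p|\ge c\frac{\|q\|^2}M\log\frac M{\|q\|}.$$
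For small $\delta_0$, the logarithmic derivative of $\|q\|$ therefore exceeds that of $\|P\|$.

(b) For such a point $x'$, (7) gives $\|P_{x',s}-P_{x,s}\|\le C$ and $|\nabla P_{x,s}(e^s(x'-x))|\le C\eta\|P_{x,s}\|$. Three eigenvalues of $P_{x,s}$ have modulus at least $c(\delta_0)\|P_{x,s}\|$. ∎

Every singular point thus has exactly one of three types as $s\to\infty$:

* **H:** $\limsup\|P_{x,s}\|\le C(n)$.
* **X:** $\|P_{x,s}\|\asymp s$ and $\delta(P_{x,s})\to0$.
* **Q:** $\|P_{x,s}\|\asymp s$ and $\liminf\delta(P_{x,s})>0$.

Let $\Sigma_*$ be the set of H- and X-points. Q-points have the property stated in Theorem A(2). By Lemma 1(a), type Q is an open condition among pairs $(u,x)$ with $x\in\Sigma(u)$.

**Examples** (cf. [AW, ASW1]). Let $P_0$ be a large multiple of $z_1z_2$ in $\mathbb R^2$, or of $x_1^2+x_2^2-2x_3^2$ in $\mathbb R^3$. Let $\beta_\epsilon$ be a continuous approximation of the Heaviside function. Apply Schauder's theorem in $B_1$ to the map
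$$v\mapsto P_0+G\beta_\epsilon(v)-G\beta_\epsilon(v)(0),$$
on functions with the symmetries of $P_0$, and let $\epsilon\to0$. This gives a symmetric solution $P_0+O(1)$ that is singular at $0$. Its quadratic part grows like $s$, since the first claim of Lemma 1(a) also holds in the plane. In the second example, $0$ is a Q-point.

## 3. No minimizing cones up to dimension five

**Proposition 2.** *No 2-homogeneous minimizer depends on at most five variables.*

*Proof.* Adding or removing dummy variables preserves minimality, so let $u=r^2g$ in $\mathbb R^5$. All integrals over $S^4$ and its hypersurfaces are divided by $|S^4|$.

Let $\theta=\int\chi_g$ and $\lambda_k=k(k+3)$. Let $c_k$ be the squared norm of the degree-$k$ component of $\chi_g$, so that $\sum_{k\ge1}c_k=\theta(1-\theta)$. The equation $-\Delta_Sg-10g=\chi_g$ gives $c_2=0$ and
$$I:=10\int g^-=\theta+10\int g^+=\sum_{k\ge1,\,k\ne2}\frac{\lambda_k}{\lambda_k-10}\,c_k.$$
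In particular $\theta\le I\le\frac94\theta(1-\theta)$.

Apply (2) to $\tau=(1-\chi_u)1_{B_1}$, with the Newtonian kernel. Expansion in spherical harmonics gives
$$\frac I{10}\ge\frac{(1-\theta)^2}{15}+\sum_{k\ge1}\frac{c_k}{(2k+3)(k+5)}.$$
Hence $\frac23(1-\theta)^2\le I-\frac5{36}c_3\le\frac{19}9\theta(1-\theta)$. It follows that $\frac6{25}\le\theta\le\frac59$, so $\sum_{k\ge1}c_k\ge0.1824$.

Let $S$ be the area of $\{g=0\}$. Its singular part has zero area, by the bound $n-2$ of [MW]. Radial test functions in (3), and the sharpness of Hardy's inequality, give $\int_{\{g=0\}}|\nabla g|^{-1}\le\frac94$. The divergence theorem on $\{g<-t\}$, with $t\downarrow0$, gives $\int_{\{g=0\}}|\nabla g|\le I$. Thus $S^2\le\frac94I$, which implies
$$\tfrac95S-\tfrac94I\le0.81.\tag{10}$$

By Crofton's formula, a random geodesic arc of length $\pi/4$ meets $\{g=0\}$ in $S/3$ points on average. Its endpoints lie in different phases with probability $2\sum c_k(1-Z_k)$, where
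$$Z_k=\frac{2\,\mathsf P_{k+1}'(1/\sqrt2)}{(k+1)(k+2)}$$
and $\mathsf P_k$ is the Legendre polynomial. So $S\ge6\sum c_k(1-Z_k)$.

Direct evaluation gives $Z_1=1/\sqrt2$, $Z_3=1/(8\sqrt2)$ and $Z_4,Z_5,Z_6<0$. Bernstein's inequality gives $|Z_k|\le2\sqrt2/(k+2)<0.315$ for $k\ge7$. Consequently
$$10.8(1-Z_k)-\frac94\,\frac{\lambda_k}{\lambda_k-10}>4.6\qquad(k\ge1,\ k\ne2).$$
The left side of (10) therefore exceeds $4.6\cdot0.1824>0.83$, a contradiction. ∎

## 4. The energy near a cross

In Sections 4 and 5, $o(1)$ refers to $M\to\infty$ with all other parameters fixed.

### Reference solutions

Let $U^0$ be the planar example, regarded as a function on $\mathbb R^n$. Let $M(s)p$ be the component of $\Pi U^0_s$ along $p$, and put $R_s=U_s^0-M(s)p$.

By (6) and (7), $\dot M$ has a positive limit and $R_s$ is bounded in $C^{1,1/2}$ on discs. On a planar annulus the sets $\{U_s^0>0\}$ are thus uniformly $C^{1,1/2}$. By the classical regularity of their Newtonian potentials, $R_s$ is bounded in $C^{1,1}$ there.

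For $P=M(s)\,p\circ O$ with $O$ orthogonal, put $U_P=U^0_s\circ O$. This is well defined by symmetry. Write $U=U_{Mp}$. Rescaling the annulus estimate gives, on fixed discs,
$$|\nabla U|\asymp M_z|z|,\qquad|D^2U|\le CM_z,\qquad M_z:=M+\log^+(1/|z|).\tag{11}$$
By the coarea formula,
$$|\{0<\pm U<t\}\cap D_R|\le C\tfrac tM\log(2+\tfrac Mt),\tag{12}$$
and the two sides are comparable when $e^{-C\sqrt M}\le t\le M$.

**Lemma 3.** (a) *Let $P,P'\in\mathcal C$ have norm at least $M$, let $b$ be a bounded vector, and put $d=P'(\cdot-b)-P$. Locally uniformly,*
$$U_{P'}(\cdot-b)-U_P=d+o(\|d\|).$$
*For $b=0$, we also have $\|\Pi(U_{P'}-U_P)-d\|\le CM^{-1/2}\|d\|$.*

(b) *Fix a disc, $\mu>0$ and a sign, and let $M'=M+O(1)$. There is a bi-Lipschitz map $\Psi$ on the disc with $\Psi(0)=0$, $U_{M'p}\circ\Psi=\pm\mu^2U$ and $D\Psi=\mu O+O(1/M)$, where $O$ is a fixed rotation.*

(c) *There is a Lipschitz field $X(z)$ with $X(0)=0$, $X\cdot\nabla U=2U$ and $DX=I+O(1/M)$.*

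*Proof.* (a) Every limit $Z$ of $R_s$ solves $-\Delta Z=\chi_p$ in the plane and grows subcubically. It has the symmetries of $p$, and satisfies $Z(0)=0$ and $\Pi Z\perp p$. By Liouville's theorem $Z$ is unique, so $R_s$ converges in $C^1_{loc}$.

Then $\partial_sR_s=2R_s-x\cdot\nabla R_s-\dot Mp$ converges too, necessarily to $0$. Moreover (6) gives $\|\partial_s\Pi R_s\|\le C|\{\chi_U\ne\chi_p\}\cap B_1|\le CM^{-1/2}$.

If $\|d\|\ge c\|P\|$, the claims follow from the boundedness of $R_s$. Otherwise one passes from $P$ to $P'(\cdot-b)$ by changing $s$ by $O(\|d\|)$ and applying a rigid motion within $O(\|d\|/M)$ of the identity. The claims then follow from the derivative bounds.

(b) We use Moser's path method. Let $O$ be the identity for $+$ and the quarter turn for $-$. Put $w=\pm\mu^{-2}U_{M'p}(\mu O\,\cdot)-U$. The annulus estimate gives $|D^iw|\le C|z|^{2-i}$ for $i\le2$. By (11), the fields $-w\nabla(U+tw)/|\nabla(U+tw)|^2$, $0\le t\le1$, have Lipschitz constant $O(1/M)$. Let $\Psi$ be their time-one flow followed by $\mu O$.

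(c) Take $X=z-(z\cdot\nabla U-2U)\nabla U/|\nabla U|^2$ and estimate in the same way. ∎

### Planar slices

For a $U$-admissible $\tau(z)$ supported in a fixed disc, put
$$\alpha=\int\tau,\qquad a=\int|\tau|,\qquad J(\tau)=\int|U\tau|+\frac1{4\pi}\iint\log|z-z'|\,\tau(z)\tau(z').$$
Define the *critical amplitude* $\kappa=\kappa(M)\geq0$ and the function $W$ by
$$\kappa^2=-16\pi\inf_{\operatorname{supp}\tau\subset\bar D_1}J(\tau),\qquad W(t)=\frac{t^2(\log t^2-1)}{16\pi}=\sup_{\lambda>0}\frac{t^2\log\lambda-\lambda}{16\pi}.$$

**Lemma 4.**

(a) *$e^{-C\sqrt M}\le\kappa\le C$, and $\kappa(M+O(1))/\kappa(M)\to1$.*

(b) *For fixed $\lambda>0$, we have $16\pi J(\tau)\ge\alpha^2\log\lambda-\lambda\kappa^2-o(a^2+\kappa^2)$. For fixed $K$ and large $M$, we have $J(\tau)\ge Ka^2-C_K\kappa^2$.*

(c) *For fixed $\delta>0$, we have $(\int_{|z|>\delta}|\tau|)^2=o(|J(\tau)|+a^2+\kappa^2)$.*

(d) *For each $t\ne0$ there is an admissible $\tau^t$, supported in $D_{o(1)}$, with $a=O(\kappa)$, $\alpha=(t+o(1))\kappa$ and $J(\tau^t)\le(W(t)+o(1))\kappa^2$.*

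*Proof.* The bound $\kappa\le C$ is clear. Let $l=C_1\sqrt M$ and $\rho=e^{-l}$, and let $\tau$ be the indicator of $\{-M\rho^2<U<0\}\cap D_{\sqrt\rho}$. By (11), $a\asymp\rho^2l$. For large $C_1$ we get $J(\tau)\le M\rho^2a-cla^2\le-a^2$. This proves the lower bound for $\kappa$.

Write $b^2=a^2+\kappa^2$. Since $|\tau|\le1$, the lower bound for $\kappa$ gives
$$\|\tau\|_{H^{-1}}^2+\iint\big|\log|z-z'|\,\tau(z)\tau(z')\big|\le Ca^2\log(2+1/a)\le C\sqrt M\,b^2.\tag{13}$$
Split $\tau=\tau'+\tau''$ with $\tau'=\tau1_{D_\delta}$. By (4) and (5),
$$\||\tau''|\|_{H^{-1}}^2\le C_\delta M^{-1}\int|U\tau''|.$$
Together with (13), this proves (c). The logarithmic form is bounded on $H^{-1}$ for supports in a fixed disc, so Young's inequality also gives
$$J(\tau)\ge J(\tau')-C_\delta M^{-1/2}b^2.\tag{14}$$

For (b) we may assume $\int|U\tau|\le C\sqrt Mb^2$, since otherwise (13) suffices. Then $\int|\tau''|=o(b)$. With $\Psi$ from Lemma 3(b), the function $\tilde\tau=\pm\tau'\circ\Psi^{-1}$ is admissible. A change of variables and (13) give
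$$J(\tilde\tau)=\mu^4\Big(J(\tau')+\frac{\log\mu}{4\pi}\alpha^2\Big)+o(b^2).\tag{15}$$
For small $\delta$ the left side is at least $-\kappa^2/16\pi$. Taking $\mu=\lambda^{-1/4}$ proves the first part of (b). For the second, apply the first to $\tau^+$ and $-\tau^-$ with $\lambda$ large; their interaction is at least $-Ca^2$.

For (d), take $\tau$ with $16\pi J(\tau)=-(1+o(1))\kappa^2$. By (b), $a=O(\kappa)$ and $|\alpha|/\kappa\to1$, because $W$ attains its minimum $-1/16\pi$ only at $\pm1$. Apply (14) and (15) with $\mu=|t|^{1/2}$ and the appropriate sign, and let $\delta\to0$ slowly.

Finally, transporting $\tau^1$ from $U$ to $U_{M'p}$ with $\mu=1$ gives $\kappa(M')\ge(1-o(1))\kappa(M)$. Exchanging $M$ and $M'$ completes (a). ∎

### The limit energy

Let $\Phi$ be the Newtonian kernel of $\mathbb R^n$. For a $U$-admissible $\tau(z,y)$ supported in a fixed ball, let $\alpha(y)$ and $a(y)$ refer to its slices, and put
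$$\mathcal J(\tau)=\int|U\tau|-\tfrac12\int\tau\,(\Phi*\tau).$$
Let $\mathcal L$ be the Fourier multiplier $\mathcal L(|\xi|)=2\log(|\xi|/2)+2\gamma_E$ on $\mathbb R^m$, where $\gamma_E$ is Euler's constant. Put
$$\mathcal J_\infty(A)=\frac1{8\pi}\langle A,\mathcal LA\rangle+\int W(A).$$
We write $A\,dy$ for the measure on the spine with density $A$.

**Lemma 5.**

(a) *For fixed $K$ and large $M$, we have $\mathcal J(\tau)\ge K\|a\|_2^2-C_K\kappa^2$.*

(b) *Suppose $\mathcal J(\tau)\le C\kappa^2$ along a sequence $M\to\infty$. Along a subsequence, $\tau/\kappa\rightharpoonup A\,dy$ with $A\in L^2$, and $\liminf\mathcal J(\tau)/\kappa^2\ge\mathcal J_\infty(A)$.*

(c) *Let $\phi=\sum t_i1_{Q_i}$ with finitely many disjoint cubes, and let $\tau=\sum\tau^{t_i}(z)1_{Q_i}(y)$. Then $\tau/\kappa\rightharpoonup\phi\,dy$ and $\limsup\mathcal J(\tau)/\kappa^2\le\mathcal J_\infty(\phi)$.*

*Proof.* Under the Fourier transform in $y$, convolution with $\Phi$ becomes $(-\Delta_z+k^2)^{-1}$ with $k=|\xi|$. Its kernel is
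$$\tfrac1{2\pi}K_0(k|z|)=-\tfrac1{2\pi}\log|z|-\tfrac1{4\pi}\mathcal L(k)+\omega(k|z|),$$
where $\omega$ is continuous, $\omega(0)=0$ and $|\omega(t)|\le C\log(2+t)$. Dominated convergence in $\xi$ proves (c).

These operators decrease with $k$. Replacing $k$ by $\min(k,N)$ therefore gives
$$\mathcal J(\tau)\ge\int J(\tau(\cdot,y))\,dy+\frac1{8\pi}\int\mathcal L(\min(|\xi|,N))|\hat\alpha|^2-\mathrm{Err}.$$
Put $\rho=|z-z'|$. The kernel in $y$ of the error term is $\frac12\omega(N\rho)$ times a Dirac mass, plus a function bounded by $C_N\sup_{[0,N\rho]}|\omega|$. So $|\mathrm{Err}|\le C_N\|a\|_2^2$. Taking $N=1$ and using Lemma 4(b) proves (a).

In (b) we now know $\|a\|_2=O(\kappa)$ and $\int|J|\,dy=O(\kappa^2)$. Lemma 4(c) shows that $\tau/\kappa$ concentrates on the spine and that $\mathrm{Err}=o(\kappa^2)$ for each $N$. The middle term is then bounded above by $C\kappa^2$ for large $M$, with $C$ independent of $N$. Hence $\alpha/\kappa$ is precompact in $L^2$. Apply Lemma 4(b) with finitely many values of $\lambda$ and pass to the limit. Then exhaust the values of $\lambda$ and let $N\to\infty$. ∎

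## 5. The second blow-up

Let $u$ minimize in a ball about $0$ whose radius tends to infinity with $M$. Put
$$f=u-U,\qquad\sigma=\chi_u-\chi_U=-\Delta f,\qquad\sigma^\rho=\sigma1_{B_\rho},\qquad H^\rho=f-\Phi*\sigma^\rho.$$
If $\tau$ is $U$-admissible and supported in $B_\rho$, then $\tau-\sigma^\rho$ is $u$-admissible. Expanding (2) gives
$$\mathcal J(\sigma^\rho)-\int H^\rho\sigma^\rho\le\mathcal J(\tau)-\int H^\rho\tau+o(1)\|\tau-\sigma^\rho\|_1^2.\tag{16}$$

Define $[\sigma]^2=\iint|x-x'|^{3-n}|\sigma(x)\sigma(x')|$. The quantity $[\,\cdot\,]$ is subadditive and rotation invariant, and $c\|\sigma\|_1\le[\sigma]\le C\|a\|_2$ for bounded supports.

For $q\in\mathcal P$ let $\beta=\|f-q\|_{L^1(B_2)}+[\sigma1_{B_2}]$. On $B_1$, the function $H^\rho-q$ equals $\Phi*(\sigma1_{B_2\setminus B_\rho})$ plus a harmonic function bounded by $C\beta$. The radii $\rho$ that separate $x$ from $x'$ form an interval of length at most $|x-x'|$. Hence
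$$\int_0^1\!\!\int|H^\rho-q|\,|\sigma^\rho|\,dx\,d\rho\le C\beta^2,\qquad|H^\rho-q|\le C_r\beta\ \text{ on }B_{r/2}\quad(r\le\rho\le1).\tag{17}$$

### Cross points stay at the critical amplitude

Let $x$ be an X-point of a local minimizer, and fix a large $T=T(n)$. For large $j$, choose $P_j\in\mathcal C$ near $P_{x,jT}$ such that
$$f_j:=u_{x,jT}-U_{P_j}\quad\text{satisfies}\quad q_j:=\Pi f_j\perp T_{P_j}\mathcal C.$$
This is possible because, by Lemma 3(a), the map $P\mapsto\pi(P_{x,jT}+P-\Pi U_P)$ is a contraction near $P_{x,jT}$. Here $\pi$ is the nearest-point projection onto $\mathcal C$.

Let $\sigma_j$, $M_j\asymp j$ and $\kappa_j$ be the associated quantities, and note that $\|q_j\|=o(M_j)$. Define $\tilde P_j$, a multiple of $P_j$, by $(U_{P_j})_T=U_{\tilde P_j}$.

**Proposition 6.** *There is $j_0=j_0(u,x)$ such that, for $j\ge j_0$,*
$$\|f_j\|_{L^1(B_2)}+[\sigma_j1_{B_2}]+\|P_{j+1}-\tilde P_j\|\le C(n)\kappa_j.$$

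*Proof.* Put $\gamma_j^2=[\sigma_j1_{B_1}]^2+\|q_j\|^2/M_j+\kappa_j^2$. By Lemma 4(a), terms that are exponentially small in $j$ are $o(\kappa_j^2)$. This lets us absorb the contribution of finitely many initial indices in the weighted sums below.

*Step 1: changing the reference.* By (6), $\Pi(f_j)_T=q_j+\eta_j$, where
$$\langle\eta_j,q\rangle=\int_{e^{-T}}^1\rho^{-n-3}\int_{B_\rho}q\sigma_j\,dx\,d\rho.$$
Thus $\|\eta_j\|\le C\gamma_j$. Since $T_{\tilde P_j}\mathcal C=T_{P_j}\mathcal C$, the contraction gives
$$\|P_{j+1}-\tilde P_j\|+\|q_{j+1}-q_j\|\le C\gamma_j.$$
The normal component of $P_{j+1}-\tilde P_j$ is $O(\gamma_j^2/M_j)$. With Lemma 3(a) this yields
$$\|q_{j+1}\|^2-\|q_j\|^2\ge2\langle\eta_j,q_j\rangle-C\gamma_j^2.\tag{18}$$
By (12) and Lemma 4(a), the slices of $\chi_{U_{P_{j+1}}}-\chi_{U_{\tilde P_j}}$ in $B_2$ have mass $O(M_j^{-1/2}\gamma_j)$. Hence $[\sigma_{j+1}1_{B_2}]\le C\gamma_j$ and
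$$\gamma_{j+1}^2\le C\big([\sigma_j1_{B_{e^{-T}}}]^2+\|q_j\|^2/M_j+\kappa_j^2\big)+o(\gamma_j^2).\tag{19}$$

*Step 2: the other modes.* Write the harmonic replacement of $f_j$ in $B_1$ as $l_j+q_j+k_j$, where $l_j$ is affine and $k_j=O(|x|^3)$. In $L^1(B_2)$ and in $L^1(\partial B_1)$,
$$f_{j+1}=(l_j)_T+q_j+(k_j)_T+O(\gamma_j).$$
For large $T$, in the $L^1(\partial B_1)$ norm,
$$\|k_{j+1}\|\le\tfrac12\|k_j\|+C\gamma_j,\qquad\|l_{j+1}\|\ge2\|l_j\|-C\gamma_j.$$
The $l_j$ are bounded by (7). Iterate the first inequality forward and the second backward. The quantity $\beta_j$ of (17), with $q=q_j$, then satisfies
$$\beta_j^2\le C\sum_i2^{-|i-j|}\gamma_i^2.\tag{20}$$

*Step 3: the gain from minimality.* Rotate so that $P_j=M_jp$. For admissible $\tau$ supported in $B_{e^{-T}/2}$, (16), (17) and Lemma 5(a) give, for any fixed $K$,
$$\langle\eta_j,q_j\rangle\ge K[\sigma_j1_{B_{e^{-T}}}]^2-C_K\kappa_j^2-C\beta_j^2+c\Big(\int q_j\tau-\mathcal J(\tau)-C\|\tau\|_1^2\Big).$$
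By (8), $\pm q_j\ge2t$ on a cylinder $D_c\times Q$ in that ball, where $t=c\|q_j\|$. We use two competitors.

* For $\tau=\tau^{\pm1}1_Q$, the bracket is at least $c\|q_j\|\kappa_j-C\kappa_j^2$.
* If $t\ge\kappa_j$, let $\tau=\pm1$ on $\{0<\mp U<t\}\cap(D_c\times Q)$ and $\tau=0$ elsewhere. By (12), $\|\tau\|_1=o(t)$ and the bracket is at least $ct^2M_j^{-1}\log(M_j/t)$. The logarithm tends to infinity.

If $t<\kappa_j$, then $\|q_j\|^2/M_j\le\kappa_j^2$ and the second competitor is not needed. Combining these bounds with (18)–(20), we obtain for every $K$ and all large $j$
$$\|q_{j+1}\|^2-\|q_j\|^2\ge K\gamma_{j+1}^2+c\|q_j\|\kappa_j-C_K\kappa_j^2-C\sum_i2^{-|i-j|}\gamma_i^2,$$
with $c$ and $C$ independent of $K$.

*Step 4: summation.* Put $Y_j=\sum_i(3/4)^{|i-j|}\|q_i\|^2$ and $S_j=\sum_i(3/4)^{|i-j|}\gamma_i^2$. Sum the last inequality against these weights, and use $\kappa_{i+1}/\kappa_i\to1$. For large $K$,
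$$Y_{j+1}-Y_j\ge\tfrac K2S_j+c\|q_j\|\kappa_j-C_K\kappa_j^2.\tag{21}$$
We have $S_j\ge\kappa_j^2$ and $S_j\ge cY_j/j$. Also $Y_j\le C(\|q_j\|^2+S_j)$, by $\|q_{i+1}-q_i\|\le C\gamma_i$ and Young's convolution inequality. So there is $L=L(K)$ such that
$$Y_j\ge L\kappa_j^2\ \Longrightarrow\ Y_{j+1}-Y_j\ge\tfrac K4S_j\ge\max(\kappa_j^2,\ cKY_j/j).$$
Since $\kappa_{j+1}/\kappa_j\to1$, the hypothesis persists once it holds for one large $j$. For $K=K(n)$ large it then forces $Y_j\gtrsim j^3$, whereas $Y_j\le Cj^2$.

Hence $Y_j<L\kappa_j^2$ for all large $j$, and (21) gives $S_j\le C\kappa_j^2$. Step 1 and (20) finish the proof. ∎

### The limit

**Proposition 7.** *Take X-points $x_k$ of local minimizers $u^k$, and indices $j=j_k$ with $j_k-j_0(u^k,x_k)\to\infty$. Rotate so that $P_j=M_jp$. Along a subsequence, $f_j/\kappa_j\to h$ in $W^{1,1}_{loc}(\mathbb R^n)$, where $-\Delta h=A\,dy$. Moreover, with $C=C(n)$:*

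(a) *$f_{j+i}/\kappa_{j+i}\to h_{iT}$ for each $i\in\mathbb Z$, and $\|h_s\|_{L^1(B_1)}+\|A_s\|_{L^2(B_1)}\le C$ for all $s\in\mathbb R$.*

(b) *$\int_{\mathbb R^n}|x|^{-n-4}(x\cdot\nabla h-2h)^2\le C$, and $\|\nabla_yf_j\|_{L^2(B_1)}\le C\kappa_j$ for large $k$.*

(c) *$A^2\log(2+|A|)\in L^1_{loc}$, and*
$$\mathcal L(|\xi|)\hat A+\widehat{A\log|A|}=0\quad\text{in }\mathbb R^m\setminus\{0\},\tag{22}$$
$$\langle\varphi,\mathcal L\varphi\rangle+\int(1+\log|A|)\varphi^2\ge0\qquad(\varphi\in C_c^\infty(\mathbb R^m)).\tag{23}$$
*In particular $A\ne0$ almost everywhere.*

*Proof.* Write $f,\sigma,\kappa$ for $f_j,\sigma_j,\kappa_j$.

(a) By Proposition 6 and Step 1 of its proof, $\beta=O(\kappa)$ at every fixed scale, where we take $q=0$. Then (16) with $\tau=0$, (17) and Lemma 5(a) give, at every fixed scale,
$$\|a\|_2^2+\int_{1/2}^1\Big(|\mathcal J(\sigma^\rho)|+\Big|\int H^\rho\sigma^\rho\Big|\Big)d\rho\le C\kappa^2.\tag{24}$$
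Here $a$ refers to $\sigma1_{B_{1/2}}$. Lemma 5(b) and elliptic compactness give $h$ and $A$.

By Lemma 3(a), any limit of $f_{j+i}/\kappa$ differs from $h_{iT}$ by an element of $T_p\mathcal C$. Such elements vanish on the spine, so by (6) the tangential part of $\Pi h_s$ is constant in $s$. It is therefore zero, and so is the difference. Proposition 6 now gives the uniform bound for $h_s$.

A change of reference alters $[\sigma]$ only by $o(\kappa)$. So, for large $k$, the constant in (24) is independent of the fixed scale. This gives the bound for $A_s$.

(b) On bounded sets $\|\sigma\|_{H^{-2}}\le C\|a\|_2$, and $\|\sigma\|_{H^{-1}}^2\le C\sqrt M\kappa^2$ by (13). Put $N=u\sigma$, so that $0\le N\le f\sigma$. Interior estimates give, locally,
$$\int f^2\le C\kappa^2,\qquad\int(|\nabla f|^2+N)\le C\sqrt M\kappa^2.\tag{25}$$
Let $\Lambda=\frac12|\nabla f|^2-N$. Let $\zeta$ be a fixed smooth radial function, constant on $B_{1/2}$ and supported in $\bar B_1$. Then
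$$\int\zeta\Lambda=\tfrac14\int f^2\Delta\zeta-\int_{1/2}^1\zeta'(\rho)\Big(\mathcal J(\sigma^\rho)-\tfrac12\int H^\rho\sigma^\rho\Big)d\rho=O(\kappa^2).\tag{26}$$

Now let $\eta(r)$ be smooth and compactly supported, and put $Y=\eta(|x|)(X(z),y)$ with $X$ from Lemma 3(c). This field is tangent to $\{U=0\}$. Since $N=u^+-\chi_Uu$,
$$\int N\operatorname{div}Y=-\int\sigma\,Y\cdot\nabla f-2\int\eta\sigma U.$$
Testing $-\Delta f=\sigma$ with $Y\cdot\nabla f$ therefore gives
$$\int\Lambda\operatorname{div}Y-\nabla f\cdot DY\,\nabla f=2\int\eta(N-f\sigma).$$
By (25), replacing $Y$ by $\eta x$ costs $O(M^{-1/2}\kappa^2)$. Use $\int\eta f\sigma=\int\eta|\nabla f|^2+\eta'f\partial_rf$ and put $Z=x\cdot\nabla f-2f$. We get
$$\int\Lambda\big((n+2)\eta+r\eta'\big)=\int\frac{\eta'}r\Big(Z^2+r^5\partial_r\frac{f^2}{r^4}\Big)+o(\kappa^2).$$

Choose $\eta$ nonincreasing, constant on $[0,r_1/2]$, equal to $r^{-n-2}$ on $[r_1,r_2]$, and zero beyond $2r_2$. Use rescalings of fixed profiles at the two ends. The left side is $O(\kappa^2)$, by (26) at the two end scales. After integration by parts, so is the term containing $f^2$. Thus
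$$\int_{r_1<|x|<r_2}|x|^{-n-4}Z^2\le C(n)\kappa^2$$
for large $k$, which proves the first claim.

The same argument applies with centres $\pm3e$, for a unit vector $e$ in the spine, and with $r_1=1$, $r_2=5$. The two functions $Z$ differ by $6\partial_ef$. This proves the second claim.

(c) Let $\phi$ be a step function. Insert the competitor of Lemma 5(c) in (16), and integrate over a compact interval of radii $\rho$ with $\operatorname{supp}\phi\Subset B_\rho$.

After division by $\kappa^2$, the terms containing $H^\rho$ converge. Indeed, the integrated interaction kernel is continuous off the diagonal and is $O(|x-x'|^{1-m})$. So the region $|x-x'|<\epsilon$ contributes only $O(\epsilon\|a\|_2^2)$.

Fatou's lemma, Lemma 5 and Lebesgue differentiation now give, for almost every $\rho$ and all rational step functions $\phi$ supported in $B_\rho$,
$$\mathcal J_\infty(A1_{B_\rho})-\int_{B_\rho}H_\infty^\rho A\le\mathcal J_\infty(\phi)-\int H_\infty^\rho\phi.$$
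Here $H_\infty^\rho=h-\Phi*(A1_{B_\rho}dy)$. Its restriction to the spine lies in $L^2(B_\rho)$ for almost every $\rho$, by Minkowski's inequality and $\|1_{\{|y|<\rho<|y'|\}}\|_{L^2(d\rho)}\le|y-y'|^{1/2}$.

In particular $\mathcal J_\infty(A1_{B_\rho})<\infty$. By dilation, mollification and approximation by step functions, we may take $\phi=A1_{B_\rho}+t\varphi$ with $\varphi\in C_c^\infty(B_\rho)$. Since $4\pi W''(t)=1+\log|t|$, second differences and monotone convergence give (23). The first variation gives
$$\int_{B_\rho}A\,\mathcal L\varphi+\int\varphi A\log|A|=4\pi\int H_\infty^\rho\varphi.$$
Take $\varphi=\Delta_y^2\varphi_0$, so that $\mathcal L\varphi=O(|y|^{-m-4})$. By (a), $|D^4H_\infty^\rho|\le C\rho^{-2}$ on $B_{\rho/2}$. Let $\rho\to\infty$ and extend by density to Schwartz functions $\varphi_0$. This gives (22). ∎

**Proposition 8.** *No 2-homogeneous function $A$ of at most three variables satisfies Proposition 7(c).*

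*Proof.* Both (22) and (23) survive adding or removing dummy variables. For (23), use the monotonicity of $\mathcal L(|\xi|)$ to add variables, and wide cutoffs to remove them. So let $A=|y|^2g(y/|y|)$ in $\mathbb R^3$, with $\int_{S^2} g^2\log(2+|g|)<\infty$.

Let $Y_k$ be a spherical harmonic of degree $k$. By Bochner's formula, away from the origin the Fourier transform of $|y|^\beta Y_k$ is $b_k(\beta)|\xi|^{-\beta-3}Y_k$, where
$$b_k(\beta)=i^{-k}2^{\beta+3/2}\,\Gamma\big(\tfrac{k+3+\beta}2\big)\big/\Gamma\big(\tfrac{k-\beta}2\big).$$
Differentiation in $\beta$ gives the transform of $|y|^2\log|y|\,Y_k$. The degree-$k$ component of (22) thus reads
$$\big(2b_k'(2)+(2\gamma_E-2\log2)b_k(2)\big)g_k+b_k(2)\,(g\log|g|)_k=0.$$
For $k=0,2$, the function $b_k$ has a simple zero at $2$, so $g_k=0$. For the other $k$ we get $(g\log|g|)_k=-\Lambda_kg_k$, where, with $\psi=\Gamma'/\Gamma$,
$$\Lambda_k=\psi\big(\tfrac{k+5}2\big)+\psi\big(\tfrac{k-2}2\big)+2\gamma_E\ge\Lambda_3=\tfrac{11}6-2\log2.$$
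Pair with heat regularizations of $g$, which converge in $L^2\log L$, and use Chebyshev's integral inequality:
$$\frac1{4\pi}\int_{S^2}\log|g|\le\frac{\int g^2\log|g|}{\int g^2}\le-\Lambda_3.$$

Beckner's sharp logarithmic uncertainty inequality [B] states that, over $\|\varphi\|_2=1$,
$$\inf\Big(\langle\varphi,\mathcal L\varphi\rangle+2\int\varphi^2\log|y|\Big)=2\psi(\tfrac34)+2\gamma_E=\pi-6\log2,$$
and the infimum is approached by radial functions. So (23) implies
$$0\le\pi-6\log2+1-\Lambda_3=\pi-4\log2-\tfrac56<-0.46,$$
a contradiction. ∎

## 6. Dimension bounds

Put $r_j=e^{-jT}$. The following covering argument is that of [CN].

**Lemma 9.** *Suppose that for each $\delta>0$ there are sets $E_j\subset E$ such that:*

* *each point of $E$ lies in $E_j$ for a set of indices $j$ of density one;*
* *for $x\in E_j$, the set $E_j\cap B_{r_j}(x)$ lies within $\delta r_j$ of a $d$-plane.*

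*Then $\dim_HE\le d$.*

*Proof.* Assume $E$ is bounded, take $\delta=r_N$, and fix $\theta>0$. Consider the points with a prescribed pattern of membership in $E_N,\dots,E_{iN}$ that has at most $\theta i$ failures. They can be covered by $C_\delta C^i\delta^{-di-n\theta i}$ balls of radius $\delta^i$. There are at most $2^i$ patterns, and each point has at most $\theta i$ failures for all large $i$. So $\dim_HE\le d+n\theta+\log(2C)/\log(1/\delta)$. Let $\theta,\delta\to0$. ∎

**Proposition 10.** *For a totally ordered family of local minimizers, $\bigcup_u\Sigma_*(u)$ is empty if $n\le5$, and has dimension at most $n-6$ otherwise.*

*Proof.* Treat the two types separately, and attach to each point a minimizer for which it has that type. At an H-point put $f_j=u_{x,jT}$ and $\kappa_j=1$, and choose $j_0$ beyond which $\|f_j\|_{C^{1,1/2}(B_2)}\le C(n)$. For both types let
$$z_j=\kappa_j^{-1}\|x\cdot\nabla f_j-2f_j\|_{L^1(B_1\setminus B_{e^{-T}})}.$$
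At an H-point, $z_j\to0$ by Weiss's monotonicity formula [MW, Thm. 4.1]. At an X-point, Proposition 7 gives $\limsup_j\sum_{i=0}^Nz_{j+i}^2\le C$ for every $N$.

Call $j$ *$\epsilon$-good* for a point if $j\ge j_0+1/\epsilon$ and $z_{j+i}\le\epsilon$ for $|i|\le1/\epsilon$. By the above, good indices have density one. Along $\epsilon$-good sequences with $\epsilon\to0$, the limits $h$ of $f_j/\kappa_j$ are 2-homogeneous. For type H they are minimizers. If $n\le5$, this already contradicts Proposition 2 or 8.

Now take two such sequences $(u,x)$ and $(u',x')$ with the same indices $j$ and with limits $h,h'$. Suppose $b_j=(x'-x)/r_j\to b$. We claim that $\partial_bh=0$ for type H, and $\partial_bA=0$ for type X. We may assume that $u'-u$ has a fixed sign, so that $|u'-u|$ is superharmonic.

*Type H.* The function $|h'(\cdot-b)-h|$ is superharmonic on $\mathbb R^n$, so its means over large balls are bounded. By homogeneity, $\int_{B_1}|h'(\cdot-b/R)-h|\le CR^{-2}$. Letting $R\to\infty$ gives first $h'=h$ and then $\partial_bh=0$.

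*Type X.* Put $d=P_j'(\cdot-b_j)-P_j$. By Lemma 3(a),
$$u'_{x,jT}-u_{x,jT}=f_j'(\cdot-b_j)-f_j+d+o(\|d\|).$$
Suppose $\|d\|/(\kappa_j+\kappa_j')\to\infty$. Then $d/\|d\|$ subconverges to a nonzero harmonic polynomial of one sign, hence to a nonzero constant. This contradicts the identity $2d(b_j)=b_j\cdot\nabla d(b_j)$.

Therefore $\|d\|\le C(\kappa_j+\kappa_j')\le C$. It follows that $\kappa'_j/\kappa_j\to1$, that the limiting spines coincide, and that $b$ lies in this spine. After division by $\kappa_j$ we obtain a nonnegative superharmonic function on $\mathbb R^n$ with Riesz measure $|A'(\cdot-b)-A|\,dy$. This measure has mass $O(R^m)$ in $B_R$. So $\int_{B_1}|A'(\cdot-b/R)-A|\le CR^{-2}$, and the claim follows as before.

Suppose finally that the plane condition of Lemma 9, with $d=n-6$ and some $\delta$, fails for $\epsilon$-good points with arbitrarily small $\epsilon$. The claim then gives a limit that is invariant in $n-5$ independent directions. This contradicts Proposition 2 or 8. ∎

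By Lemmas 1(b) and 9, the Q-points have dimension at most $n-3$. If $n=3$, Lemma 1(b) shows that they are isolated in $\Sigma$. This proves Theorem A apart from sharpness, which follows from the next lemma.

## 7. Linearization away from $\Sigma_*$

**Lemma 11.** *Let $u_0$ be a solution, $x_0\notin\Sigma_*(u_0)$ and $\theta>0$. There is $r_0>0$ such that (4) holds on every ball $B_{2r}(x)\subset B_{r_0}(x_0)$, for all solutions $u$ sufficiently close to $u_0$ in the locally uniform topology.*

*Proof.* This is immediate unless $x_0$ is a Q-point. In that case fix a small $\delta_0<\liminf\delta(P_{x_0,s})$, then a small $\eta$, then a large $K$, and finally a large $s_1$. For $(u,x)$ near $(u_0,x_0)$, condition (9) holds strictly at $s_1$, the norm $\|P_{x,s_1}\|$ is large, and $\delta(P_{x,s_1})>\delta_0$.

Let $s(x)\le\infty$ be the first later time at which equality holds in (9). Until then, $\|P_{x,s}\|$ increases and $\delta(P_{x,s})\ge\delta_0$.

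Let $\rho(x)$ be the supremum of the radii $r\le e^{-s_1}$ such that on $B_r(x)$ either $|u|\ge Kr^2$, or $\partial_eu\ge Kr$ for some $e$. The function $\rho$ is 1-Lipschitz. At time $s(x)$ the affine part in (7) dominates on a ball of radius $c\eta$, so $\rho(x)\ge c\eta e^{-s(x)}$.

Lemma 1(b) therefore applies to the set $\{\rho\le\lambda r\}$ at all scales between $C\lambda r/\eta$ and $r$. Iterating it, with $\eta$ small, gives
$$|\{\rho\le\lambda r\}\cap B_r|\le C\lambda^{5/2}r^n$$
for all small balls near $x_0$, with $C$ independent of $K$. Hence $r^{-n}\int_{B_r}\rho^{-9/4}\le Cr^{-9/4}$.

The Fefferman–Phong inequality [F] says that a weight $w$ with $r^{2p-n}\int_{B_r}w^p\le C$ on all balls, for some $1<p\le n/2$, satisfies $\int w\zeta^2\le C\int|\nabla\zeta|^2$. It applies to $w=\rho^{-2}$ near $x_0$, with $p=9/8$.

Cover $B_r(x)$, with bounded overlap, by balls of radius $\min(\rho,r)/8$. Sum the elementary estimate (4) over these balls and use this inequality. We obtain (4) on $B_r(x)$ with constant $C/K$. ∎

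By (1) and Lemma 11, every solution is a minimizer near a Q-point. Extend the three-dimensional example of Section 2 constantly to $\mathbb R^n$. Near $0$ it is a minimizer with an $(n-3)$-dimensional singular set. **This completes the proof of Theorem A.** ∎

Let $u,u'$ be solutions as in Lemma 11, with $\theta$ small. Put $f=u'-u$ and $\sigma=-\Delta f$, so that $|\sigma|\le1_{\{|u|\le|f|\}}$. Caccioppoli's inequality, (4), interpolation and the standard absorption lemma give the first estimate below. The second then follows from (5).
$$\|\nabla f\|_{L^2(B_r)}\le Cr^{-1-n/2}\|f\|_{L^1(B_{2r})},\qquad\||\sigma|\|_{H^{-1}(B_r)}\le C\theta r^{-1-n/2}\|f\|_{L^1(B_{4r})}.\tag{27}$$
Write $\|f\|_{x,r}$ for the root mean square of $f$ on $B_r(x)$.

**Lemma 12.** *Let $u_0$ be a local minimizer and $V=V_{u_0}$. The following hold locally outside $\Sigma_*(u_0)$.*

(a) *The trace map $H^1\to L^2(V)$ is compact.*

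(b) *Let $u_k,u_k'\to u_0$ be solutions, and suppose $h_k=(u_k'-u_k)/\epsilon_k$ is bounded in $L^1$. Then $h_k$ is bounded in $H^1$, $|\Delta h_k|$ is bounded in $H^{-1}$, and every limit solves $-\Delta h=Vh$.*

(c) *Let $1<\beta<2$. For solutions $u,u'$ near $u_0$ and small $r$,*
$$\|f\|_{x,r}\le2^\beta\|f\|_{x,r/2}\ \Longrightarrow\ \|f\|_{x,r/2}\le2^\beta\|f\|_{x,r/4}.$$

*Proof.* (a) Apply Lemma 11 to $t\zeta$ and let $t\to0$. This gives $\int\zeta^2dV\le\theta\int|\nabla\zeta|^2+C_\theta\int\zeta^2$ for every $\theta>0$.

(b) The bounds are (27). Near a regular point of the free boundary,
$$-\Delta h_k=\int_0^1h_k\,V_{(1-t)u_k+tu_k'}\,dt.$$
This converges to $Vh$, by $C^1$ convergence and compactness of traces. By Theorem A, $\Sigma$ has zero capacity, so the equation extends across it.

(c) Otherwise (27), with $\theta\to0$, produces a harmonic function $h$ with $\|h\|_{0,1/2}=1$, $\|h\|_{0,1}\le2^\beta$ and $\|h\|_{0,1/4}\le2^{-\beta}$. Write $\|h\|_{0,r}^2=\sum c_k(2r)^{2k}$ with $c_k\ge0$. Then $\sum c_k=1$ and $\sum c_k(4^{k-\beta}+4^{\beta-k})\le2$. This is impossible because $\beta$ is not an integer. ∎

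## 8. Generic regularity

### Nondegenerate data

Let $G$ be the Green operator of $\Omega$. Let $Z_L$ be the closed set of data that have a minimizer $u$ with $D_u(\tau)\ge\|\tau\|_1^2/L$ for all admissible $\tau$.

**For every $g$, we have $g+t\in\bigcup_LZ_L$ for almost every $t$.** Indeed, minus the minimal energy is the convex Lipschitz function
$$F(t)=\max_{0\le\chi\le1}\Big(\tfrac12\int\chi G\chi+\int(\bar g+t)\chi\Big),$$
and $\chi_u$ is a maximizer. For almost every $t$ there is $C$ with $F(t+\epsilon)\le F(t)+\epsilon\int\chi_u+C\epsilon^2$ for all $\epsilon$. Testing with $\chi_u+\tau$ gives $D_u(\tau)\ge(\int\tau)^2/4C$. It remains to note that $D_u(\tau)\ge D_u(\tau^+)+D_u(-\tau^-)$.

Let $g\in Z_L$, let $u'$ be a minimizer with datum $g+\varphi$, and put $\sigma=\chi_{u'}-\chi_u$. For a measurable set $N\subset\Omega$, add the inequalities for $D_u(\sigma1_N)$ and $D_{u'}(-\sigma1_N)$. This gives
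$$L^{-1}\|\sigma1_N\|_1^2\le\int_N\big(\bar\varphi+G(\sigma1_{\Omega\setminus N})\big)\sigma.\tag{28}$$
In particular $\|\sigma\|_1\le L\|\varphi\|_\infty$, and the minimizer with datum $g$ is unique.

### The set $\Sigma_*$

**Proposition 13.** *There is $\varepsilon_n\in(0,1)$ with the following property. For every $g$ and almost every $t$, the minimizer $u^t$ with datum $g+t$ satisfies $\mathcal H^d(\Sigma_*(u^t))=0$ whenever $d\ge0$ and $d>n-8-\varepsilon_n$.*

*Proof.* Consider only $t$ in a bounded interval with $g+t\in\bigcup Z_L$. For $t<t'$, the function $\min(u^t,u^{t'})$ is a minimizer with datum $g+t$, so it equals $u^t$. Thus $u^{t'}-u^t$ is superharmonic and at least $t'-t$.

By (28) and Lemma 12, the difference quotients at $t$ subconverge to a superharmonic function $w^t\ge1$. It solves $-\Delta w=V_{u^t}w$ outside $\Sigma(u^t)$.

Let $v$ and $w$ be corresponding rescalings of $u^t$ and $w^t$, and put $\mu=\inf_{B_1}w$. Take $\eta\in C_c^\infty(B_1\setminus\Sigma)$ and $\phi=\eta\,\partial_ev$. Test the equation for $w$ with $\phi^2/(w-\mu/2)$, and use $-\Delta\partial_ev=V\partial_ev$. This gives
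$$\frac\mu2\int\frac{\phi^2}w\,dV\le\int|\nabla\phi|^2-\int\phi^2dV=\int(\partial_ev)^2|\nabla\eta|^2.$$
Since $\int\phi\,dV=-\int\chi_v\partial_e\eta$, the Cauchy–Schwarz inequality yields
$$\frac\mu2\Big(\int\chi_v\,\partial_e\eta\Big)^2\le\int_{B_1}w\,dV\cdot\int(\partial_ev)^2|\nabla\eta|^2.\tag{29}$$
As $\Sigma$ has zero capacity, (29) holds for all $\eta\in C_c^\infty(B_1)$.

Let $x\in\Sigma_*(u^t)$. For all large $j$ there are a unit vector $e$ and a function $\eta$ with $\|\eta\|_{C^3}\le1$ such that $v=u^t_{x,jT}$ satisfies
$$\Big|\int\chi_v\,\partial_e\eta\Big|\ge c(n)\kappa_j,\qquad\|\partial_ev\|_{L^2(B_1)}\le C(n)\kappa_j.\tag{30}$$
This follows by compactness.

* For type X, take $e$ in the spine and use Proposition 7. The limit $A$ is nonzero and decays quadratically at $0$, so it is nonconstant in $B_1$.
* For type H, where $\kappa_j=1$, the limit is a minimizer that vanishes at $0$. It is not identically zero in $B_1$, by (2). So it takes both signs there, by the strong maximum principle.

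Now let $x'\in\Sigma(u^{t'})$, with $r=|x-x'|$ small. The means of $|u^{t'}-u^t|$ over $B_R(x)$, for $R\ge r$, are at most $Cr^2\log(1/r)$. For $\tau$ between $t$ and $t'$, and for $r_j\ge\sqrt r$, it follows that
$$\|u^\tau_{x,jT}-u^t_{x,jT}\|_{H^1(B_1)}\le C\sqrt{r_j}=o(\kappa_j).$$
So (30) also holds for $u^\tau$ at these scales, provided $j$ is large.

Let $m_j$ be the mean of $w^\tau$ over $B_{r_j}(x)$. By (29), (30) and the weak Harnack inequality, the Riesz measure of $w^\tau$ has mass at least $cr_j^{n-2}m_{j-1}$ in that ball. Hence $m_j\ge(1+c(n))m_{j-1}$. At $r_j\approx\sqrt r$ we get $m_j\ge c_xr^{-2\varepsilon_n}$, for a suitable $\varepsilon_n$.

The mean of $u^\tau$ over this ball is monotone in $\tau$, and its derivative is $m_j$ almost everywhere. Integrating in $\tau$ gives
$$|t-t'|\le|x-x'|^{2+\varepsilon_n}\qquad\text{whenever }|x-x'|\le r_x.$$

Split $\bigcup_t\Sigma_*(u^t)$ into countably many pieces on which $r_x$ is bounded below. By Proposition 10, each piece has covers by sets of diameters $d_i$ with $\sum d_i^{d+2+\varepsilon_n}$ arbitrarily small. This sum bounds the upper integral over $t$ of the $\mathcal H^d_\infty$-content of the part of $\Sigma_*(u^t)$ in that piece. ∎

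### Q-points

To remove Q-points we use $n+1$ parameters. They are constructed by a Runge argument and counted as in Bulinskaya's lemma on random fields.

**Proposition 14.** *Let $0\ne g_0\in Z_L$, and let $x_0$ be a Q-point of its minimizer $u_0$. There are closed neighbourhoods $\mathcal N$ of $g_0$ and $B$ of $x_0$, and a finite-dimensional space $\mathcal V\subset C^\infty(\partial\Omega)$, such that*
$$\{g\in Z_L\cap\mathcal N:\ \Sigma(u_g)\cap B\ne\emptyset\}$$
*meets every translate of $\mathcal V$ in a Lebesgue null set.*

*Proof. Step 1: a tube.* Since $\dim\Sigma\le n-3$, a polygonal arc in $\Omega\setminus\Sigma_*$ joins $x_0$ to a boundary point where $g_0\ne0$. Fix neighbourhoods $O_1\Subset O_2\Subset O_3$ of the arc in $\mathbb R^n$ such that $\bar O_3$ misses $\Sigma_*$ and $g_0\ne0$ on $\bar O_3\cap\partial\Omega$. Minimizers with nearby data do not vanish near that part of $\partial\Omega$.

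Let $V=V_{u_0}$, and let $\vartheta>0$ be fixed below. The arc is $V$-null. By Lemma 12(a), it has connected open neighbourhoods $\omega_0\Subset\omega_1\Subset O_1$ such that
$$\int_{\omega_1}\zeta^2dV\le\vartheta\|\zeta\|_{H^1(O_2\cap\Omega)}^2.\tag{31}$$

*Step 2: approximate solutions determine the response.* Let $\tilde h\in C_c^\infty(\omega_0)$. Put $\mathfrak r=\Delta\tilde h+V\tilde h$, $\varrho=\|\mathfrak r\|_{H^{-1}(\Omega)}$ and $\varphi=\tilde h|_{\partial\Omega}$.

Take data $g_k\in Z_L$ and $g_k+\epsilon_k\varphi_k$, both tending to $g_0$, with $\varphi_k\to\varphi$ uniformly. Their minimizers $u_k,u_k'$ tend to $u_0$. By (28), $(u_k'-u_k)/\epsilon_k$ subconverges to $h=\bar\varphi+G\nu$, where $\nu$ is a finite measure. By Lemma 12, $\nu=Vh$ in $O_3$. We claim that, for small $\vartheta$,
$$X:=\|h-\tilde h\|_{H^1(O_2\cap\Omega)}\le C\varrho.\tag{32}$$
In this step the constants are independent of $\vartheta$ and $\tilde h$.

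Let $\nu'=\nu-V\tilde h$ and $Y=|\nu'|(\Omega)$. Then $h-\tilde h=G\nu'+G\mathfrak r$, and $\nu'=V(h-\tilde h)$ in $O_3$. Caccioppoli's inequality and Lemma 12(a) give $X\le C(Y+\varrho)$.

Choose $\eta\in C_c^\infty(\omega_1)$ with $0\le\eta\le1$ and $\eta=1$ on $\omega_0$. Apply (28) to $N_\lambda=\{\eta\le\lambda\}$ and integrate over $\lambda\in(0,1)$. The resulting kernel $(\eta(x')-\eta(x))^+G(x,x')$ is continuous off the diagonal and bounded by a multiple of $|x-x'|G(x,x')$. The $H^{-1}$ bound in Lemma 12(b) therefore lets us pass to the limit. Mass escaping to $\partial\Omega$ contributes nothing, since the integrands vanish there.

We have $\bar\varphi+G(V\tilde h)=\tilde h+G\mathfrak r$, and $\tilde h=0$ on $N_\lambda$. The limit inequality thus reads
$$\frac1L\Big(\int(1-\eta)\,d|\nu'|\Big)^2\le\int_0^1\!\!\int_{N_\lambda}\psi_\lambda\,d\nu'\,d\lambda,\qquad\psi_\lambda=G\big(\nu'1_{\{\eta>\lambda\}}+\mathfrak r\big).$$
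By (31), $|\nu'|(\omega_1)\le C\vartheta X$ and $\|\psi_\lambda\|_{H_0^1}\le C(\vartheta X+\varrho)$. Outside $O_1$, the function $\psi_\lambda$ obeys the same bound pointwise, because it is harmonic outside $\bar\omega_1$. Hence
$$(Y-C\vartheta X)_+^2\le CL(\vartheta X+\varrho)(X+Y).$$
Together with $X\le C(Y+\varrho)$, this proves (32) for small $\vartheta$, which we now fix.

*Step 3: Runge approximation.* Let $\rho$ be small, and let $\ell$ be affine with $\|\ell\|_{x_0,\rho}=1$. Let $\zeta_0\in C_c^\infty(B_{4\rho}(x_0))$ equal $\ell$ on $B_{3\rho}(x_0)$. Then
$$(\Delta+V)\zeta_0=1_{B_{3\rho}(x_0)}V\ell+\mathfrak r_1,$$
where $\mathfrak r_1$ has compact support in $O=\omega_0\setminus\bar B_{2\rho}(x_0)$. By Lemma 11, the first term has $H^{-1}$ norm $o(\rho^{n/2-1})$ as $\rho\to0$.

We show that $\mathfrak r_1$ lies in the $H^{-1}(\Omega)$-closure of $(\Delta+V)C_c^\infty(O)$. Suppose $\xi\in H_0^1(\Omega)$ annihilates this space. Its zero extension solves $(\Delta+V)\xi=0$ in $O$ and vanishes on the nonempty open set $O\setminus\bar\Omega$.

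Vanishing propagates within each phase by harmonicity. It also propagates across regular free boundary points: the trace of $\xi$ vanishes there, so $V\xi=0$ and $\xi$ is harmonic. Since $O\setminus\Sigma$ is connected, $\xi=0$ in $O$. The Hahn–Banach theorem gives the assertion.

We thus obtain $\tilde h_\ell\in C_c^\infty(\omega_0)$, equal to $\ell$ on $B_{2\rho}(x_0)$, with $\varrho=o(\rho^{n/2-1})$. Do this for an orthonormal basis of the affine functions and extend linearly. Let $\varphi_\ell=\tilde h_\ell|_{\partial\Omega}$, and let $\mathcal V$ be the space of these traces. By (32) and Sobolev's inequality, every corresponding limit $h$ satisfies
$$\|h-\ell\|_{x_0,2\rho}\le o(1)\|\ell\|_{x_0,\rho}\qquad(\rho\to0).$$

*Step 4: counting.* Let $\beta=1+\frac1{2(n+1)}$, and fix $\rho$ small. Affine functions satisfy $\|\ell\|_{x,\rho}\le2\|\ell\|_{x,\rho/2}$. By Step 3 and compactness there are neighbourhoods $\mathcal N$ and $B$ with the following property. If $g,\,g+\varphi_\ell\in Z_L\cap\mathcal N$ and $x\in B$, then the difference $f$ of the two minimizers satisfies
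$$c\|\ell\|\le\|f\|_{x,\rho}\le2^\beta\|f\|_{x,\rho/2}.$$
In particular $\ell\mapsto\varphi_\ell$ is injective. Iterating Lemma 12(c) gives $\|f\|_{x,r}\ge c\|\ell\|r^\beta$ for $r\le\rho$.

If both minimizers have a singular point in $B_r(x)$, then also $\|f\|_{x,r}\le Cr^2\log(1/r)$. So, within a translate of $\mathcal V$, the data in $Z_L\cap\mathcal N$ with a singular point in $B_r(x)$ form a set of diameter $O(r^{2-\beta}\log(1/r))$.

Cover $B$ by $O(r^{-n})$ such balls. The set in the statement has measure at most
$$Cr^{-n}\big(r^{2-\beta}\log(1/r)\big)^{n+1}=Cr^{1/2}\log^{n+1}(1/r),$$
which tends to $0$. ∎

### Proof of Theorem B

We use the following facts from [HSY]. In a complete metric linear space, a Borel set that is null in every translate of some finite-dimensional subspace is *shy*. Countable unions of shy sets are shy, and shy sets have empty interior.

The complement of $\bigcup Z_L$ is shy. By Proposition 14 and Lindelöf's theorem, so is the set of data that have a minimizer with a Q-point. This set is $F_\sigma$, because minimizers with convergent data are precompact and type Q is a relatively open condition. It is therefore meagre.

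Fix a compact set $K\subset\Omega$, a number $\epsilon>0$, and $d\ge0$ with $d>n-8-\varepsilon_n$. The data that have a minimizer with $\mathcal H_\infty^d(\Sigma_*\cap K)\ge\epsilon$ form a closed set, since $\Sigma_*$ is upper semicontinuous. By Proposition 13 this set is shy, hence nowhere dense.

Take the union over countably many $K$, $\epsilon$ and $d$, including $d=0$ when $n\le8$. Outside this union and the meagre set above, all assertions of Theorem B hold. ∎

## References

[AW] J. Andersson, G. S. Weiss, *Cross-shaped and degenerate singularities in an unstable elliptic free boundary problem*, J. Differential Equations 228 (2006).

[ASW1] J. Andersson, H. Shahgholian, G. S. Weiss, *On the singularities of a free boundary through Fourier expansion*, Invent. Math. 187 (2012).

[ASW2] J. Andersson, H. Shahgholian, G. S. Weiss, *The singular set of higher dimensional unstable obstacle type problems*, Rend. Lincei Mat. Appl. 24 (2013).

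[B] W. Beckner, *Pitt's inequality and the uncertainty principle*, Proc. Amer. Math. Soc. 123 (1995).

[CKT] S. Chanillo, C. E. Kenig, T. To, *Regularity of the minimizers in the composite membrane problem in $\mathbb R^2$*, J. Funct. Anal. 255 (2008).

[CMS] O. Chodosh, C. Mantoulidis, F. Schulze, *Generic regularity for minimizing hypersurfaces in dimensions 9 and 10*, arXiv:2302.02253.

[CN] J. Cheeger, A. Naber, *Lower bounds on Ricci curvature and quantitative behavior of singular sets*, Invent. Math. 191 (2013).

[F] C. Fefferman, *The uncertainty principle*, Bull. Amer. Math. Soc. 9 (1983).

[FMP] L. Ferreri, I. Mazari-Fouquer, R. Prunier, *Unstable free boundary problems in optimal control theory: existence and regularity*, arXiv:2605.00694.

[FRS] A. Figalli, X. Ros-Oton, J. Serra, *Generic regularity of free boundaries for the obstacle problem*, Publ. Math. IHÉS 132 (2020).

[FY] X. Fernández-Real, H. Yu, *Generic properties in free boundary problems*, arXiv:2308.13209; *Linearized equation and generic regularity in the Alt–Caffarelli problem*, arXiv:2510.18330.

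[HSY] B. Hunt, T. Sauer, J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

[MW] R. Monneau, G. S. Weiss, *An unstable elliptic free boundary problem arising in solid combustion*, Duke Math. J. 136 (2007).
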